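\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assume}[thm]{Condition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\pp}{\partial}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up in the whole supercritical range]
{Blow-up in the whole supercritical range for an anisotropic surface quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the active scalar equation in the plane with velocity
$u=\nabla^\perp(\mathcal R_2^2-\mathcal R_1^2)\Lambda^{-1}\theta$ and dissipation $\kappa(-\Delta)^\alpha$. As in the surface quasi-geostrophic (SQG) equation, the drift is incompressible, Hamiltonian and given by an odd Fourier multiplier of order zero. We prove that for every $\alpha<\frac12$ there are smooth compactly supported data whose solutions blow up in finite time. There is no force and no boundary. The critical exponent $\alpha=\frac12$ is therefore the exact threshold for global regularity. Blow-up persists when the dissipation is weaker than critical only by a factor $(\log\Lambda)^\gamma$ with $\gamma>1$.
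\end{abstract}

\maketitle

\section{Introduction}

We study singularity formation for the dissipative active scalar equation
\begin{equation}\label{main}
\left\{
\begin{array}{l}
\pp_t\theta+u\cdot\nabla\theta+\LL\theta=0,\quad x\in\R^2,\ t>0,\\
u=\nabla^\perp\A\theta,\quad \A=(\mathcal R_2^2-\mathcal R_1^2)\Lambda^{-1},
\end{array}
\right.
\end{equation}
with data $\theta(\cdot,0)=\theta_0\in C_c^\infty(\R^2)$. We write $\nabla^\perp=(-\pp_2,\pp_1)$, $\Lambda=(-\Delta)^{1/2}$ and $\mathcal R_l=\pp_l\Lambda^{-1}$. The model dissipation is $\LL=\kappa(-\Delta)^\alpha$. The symbol and the kernel of $\A$ are
$$
\frac{\xi_1^2-\xi_2^2}{|\xi|^3}\qquad\mbox{and}\qquad K(z)=\frac{z_2^2-z_1^2}{2\pi|z|^3}.
$$

Deleting the factor $\mathcal R_2^2-\mathcal R_1^2$ turns \eqref{main} into the dissipative SQG equation \cite{CMT}. The two equations have the same scaling, the same maximum principle and the same $L^p$ bounds. In both, $u$ is a divergence-free Calder\'on--Zygmund transform of $\theta$ with odd symbol, and the operator producing the stream function is self-adjoint and translation invariant.

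Chae, Constantin and Wu \cite{CCW} proved global regularity for a large family of active scalars when the order of the dissipation exceeds the order of $\nabla u$, and they singled out the supercritical case as the open problem. For drifts of order zero the dividing value is $\alpha=\frac12$. Regularity at this value is due to Kiselev, Nazarov and Volberg \cite{KNV} and to Caffarelli and Vasseur \cite{CV}; see also \cite{CVi}. Dabkowski, Kiselev, Silvestre and Vicol \cite{DKSV} went slightly further. Under mild assumptions on the symbol $\Phi(|\xi|)$ of the dissipation, they proved regularity for SQG when $\int^\infty\Phi(k)k^{-2}dk=\infty$.

These thresholds are known to be sharp for the Burgers equation \cite{KNS,DKSV} and for linear equations with a prescribed incompressible drift \cite{SVZ}. For the compressible one-dimensional model whose drift is the Hilbert transform, Li and Rodrigo \cite{LR} proved blow-up when $\alpha<\frac14$. For incompressible active scalars the closest results concern inviscid equations. Tao \cite{Tao} built an SQG-type equation with blow-up, using a stream function operator that is not self-adjoint. Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} and Zlato\v s \cite{Zl} found singularities for generalized SQG equations on the half-plane, with drifts smoother than that of SQG. C\'ordoba, Dom\'inguez, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CDLM} treated more singular drifts in the plane, with a force. Zheng \cite{Zh} and Dai \cite{Dai} recently obtained unforced blow-up for the porous media equation, whose even multiplier amplifies small oscillations exponentially. As explained in \cite{CDLM}, odd multipliers lack this mechanism.

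We show that the thresholds are sharp for a nonlinear, incompressible, Hamiltonian drift in the plane. The dissipation may be any operator of the following kind.

\begin{assume}\label{cond}
$\LL=\int_0^\infty(I-e^{s\Delta})\,d\mu(s)$ for a measure $\mu\ge0$, and the symbol $\Phi(|\xi|)$ of $\LL$ satisfies
$$
\int_1^\infty\frac{\Phi(k)}{k^2}\,dk<\infty,\qquad\mbox{or equivalently}\qquad \int_0^\infty\min\{1,\sqrt s\}\,d\mu(s)<\infty .
$$
\end{assume}

Examples are $\LL=0$ and $\LL=\kappa(-\Delta)^\alpha$ with $0<\alpha<\frac12$. The choice $d\mu=s^{-3/2}(\log(e+1/s))^{-\gamma}ds$ gives $\Phi(k)\approx k(\log k)^{-\gamma}$ for large $k$, and is admissible when $\gamma>1$.

Call a function \emph{symmetric} if it is odd in $x_1$, odd in $x_2$, and invariant under the exchange of $x_1$ and $x_2$. Let $Q=(0,\infty)^2$, $d(x)=\min\{|x_1|,|x_2|\}$, and let $(r,\vt)$ be polar coordinates. Our solutions are attracted to the discontinuous pattern $\operatorname{sgn}(x_1x_2)$. Its stream function is $\psi_*=4\int_0^{x_1}\!\int_0^{x_2}K$, and in $Q$
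\begin{equation}\label{ustar}
\begin{gathered}
\psi_*=\tfrac2\pi\big(x_1\artanh(\sin\vt)-x_2\artanh(\cos\vt)\big),\\
u_*=\nabla^\perp\psi_*=\tfrac2\pi\big(\artanh(\cos\vt)-2\cos\vt,\ \artanh(\sin\vt)-2\sin\vt\big).
\end{gathered}
\end{equation}
This flow enters along the diagonals, where the pattern is constant, and leaves along \emph{both} axes. It thus compresses all four fronts, whereas the SQG flow of the same pattern thickens two of them. A smooth solution has a deficit $1-\theta$ near the axes, which $u_*$ tends to expel from the origin. Near the origin the deficit is not small and generates a velocity comparable to $u_*$. The next inequality shows that $u_*$ nevertheless prevails.

\begin{thm}\label{ineq}
Let $w=x_1x_2/|x|$ and $W=-u_*\cdot\nabla w$. Then $W\ge0.47\,w/|x|$ in $Q$, and every real symmetric $g\in L^2(\R^2)$ satisfies
\begin{equation}\label{key}
-\int_Q g\,(\nabla^\perp\A g)\cdot\nabla w\,dx\le0.997\int_Q Wg^2\,dx .
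\end{equation}
\end{thm}

All that matters in \eqref{key} is that the constant is less than $1$. Our main result is the following.

\begin{thm}\label{blow}
Let $\LL$ satisfy Condition \ref{cond}. There are an absolute constant $C$ and a number $\varepsilon_0=\varepsilon_0(\LL)>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and let $\theta_0\in C_c^\infty(B_2)$ be symmetric, with
$$
0\le\theta_0\le1\ \mbox{ in }Q,\qquad \theta_0=1\ \mbox{ on }\{x\in Q:\ |x|\le1,\ d(x)\ge\varepsilon\}.
$$
Then the smooth solution of \eqref{main} has maximal existence time $T_*\le C\varepsilon$, and
$$
\int_0^{T_*}\|\nabla\theta(t)\|_{L^\infty}\,dt=\infty .
$$
\end{thm}

Two special cases deserve separate statements. For $\alpha\ge\frac12$ the known regularity proofs apply to \eqref{main}, because they need only that $u$ is a divergence-free singular integral of $\theta$ (see \cite{CV} for $\alpha=\frac12$ and \cite{CW99} for $\alpha>\frac12$). Theorem \ref{blow} supplies the converse.

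\begin{cor}
Let $\LL=\kappa(-\Delta)^\alpha$ with $\kappa>0$ and $0<\alpha\le1$. All solutions of \eqref{main} with data in $C_c^\infty(\R^2)$ are globally smooth if and only if $\alpha\ge\frac12$. If $\alpha<\frac12$ and $0\le\gamma<1-2\alpha$, there are blow-up data of arbitrarily small $C^\gamma$ norm.
\end{cor}

The last assertion follows from the scaling $\theta\mapsto\lambda^{2\alpha-1}\theta(\lambda x,\lambda^{2\alpha}t)$. Condition \ref{cond} also reaches the integral condition of \cite{DKSV} from the other side.

\begin{cor}
For every $\gamma>1$, equation \eqref{main} with the above dissipation of symbol $\Phi(k)\approx k(\log k)^{-\gamma}$ has solutions that start in $C_c^\infty(\R^2)$ and blow up in finite time.
\end{cor}

To our knowledge, Theorem \ref{blow} is the first blow-up result for an unforced incompressible active scalar in the plane that covers every supercritical order. We know of no earlier blow-up for an unforced equation in the plane with a divergence-free odd multiplier, even when $\LL=0$.

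We do not settle the problem for SQG itself. The symbol of $\A$ is not radial and changes sign, and the proof uses this. What follows for SQG is that no proof of supercritical regularity can rest only on the common properties listed above. The argument is by contradiction and does not describe the solution at time $T_*$.

Several ingredients come from earlier work. The pattern $\operatorname{sgn}(x_1x_2)$ was introduced by Bahouri and Chemin \cite{BC}, and collapse toward a corner drives the results of \cite{KS,KRYZ,Zl}. The symmetrization of moments is that of Iftimie, Sideris and Gamblin \cite{ISG}. Following a front through all scales with summable dissipative losses is the strategy of \cite{KNS,DKSV}, and Lemma \ref{local} uses the relative entropy method \cite{Daf}. The new points are the outflow along both axes, inequality \eqref{key}, and the use of Lemma \ref{local} in place of pointwise barriers, which are not available when the velocity is only in $BMO$.

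Section \ref{sec2} deduces Theorem \ref{blow} from Theorem \ref{ineq}, and Section \ref{sec3} proves Theorem \ref{ineq}.

\section{Proof of Theorem \ref{blow}}\label{sec2}

We begin with some notation. Condition \ref{cond} gives $\LL f(x)=\int(f(x)-f(x+z))J(z)\,dz$, where $J$ is a mixture of Gaussians. Hence $J$ is radially nonincreasing, $|\nabla^kJ(z)|\le C_k|z|^{-k}J(z/2)$, and
$$
m(r):=\int\min\{r,|z|\}J(z)\,dz\to0\quad\mbox{as }r\to0 .
$$
Let $\tilde y=(-y_1,y_2)$ and $\bar y=(y_1,-y_2)$. For bounded $g$ on $Q$ put
$$
u[g]=\nabla^\perp\!\int_Q\GG(\cdot,y)g(y)\,dy,\qquad
\GG(x,y)=K(x-y)-K(x-\tilde y)-K(x-\bar y)+K(x+y).
$$
Thus $u[1]=u_*$. The kernel $\GG$ is symmetric in $(x,y)$ and odd in each coordinate. For $|y|\ge2|x|$ this gives
\begin{equation}\label{far}
|\pp_{x_2}\GG|\le C|x_1||y|^{-3},\qquad|\pp_{x_1}\GG|\le C|x_2||y|^{-3},\qquad|\nabla_x^k\GG|\le C_k|y|^{-1-k}.
\end{equation}

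Let $\mathbf e=(1,1)/\sqrt2$. By \eqref{ustar},
$$
u_*(\mathbf e)=-v\mathbf e,\qquad v=\tfrac2\pi\big(2-\sqrt2\artanh(1/\sqrt2)\big)\approx0.48,\qquad\nabla u_*(\mathbf e)=0 .
$$
With $b_0$ the absolute constant in Lemma \ref{local} below, we can therefore fix $a\in(0,\frac1{25})$ such that
\begin{equation}\label{aper}
\big\|a^{-1}\big(u_*(\mathbf e+a\,\cdot\,)+v\mathbf e\big)\big\|_{C^3(B_3)}\le b_0/2 .
\end{equation}
Let $\Gamma$ be the cone $\{|x/|x|-\mathbf e|\le a\}$.

We need a cutoff through which $u_*$ enters only inside $\Gamma$. There is a function $q$, smooth away from $0$, homogeneous of degree one, even in each variable and invariant under their exchange, such that for some constant $M$
\begin{equation}\label{gauge}
\frac{2|x|}M\le q\le|x|,\qquad u_*\cdot\nabla q>0\ \mbox{ in }Q\setminus\Gamma,\qquad u_*\cdot\nabla q\ge c\log\frac{|x|}{d(x)}-C .
\end{equation}
Indeed, $u_{*,2}-u_{*,1}$ vanishes at $\vt=\pi/4$, and its $\vt$-derivative is
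$$
\tfrac2\pi(\cos\vt+\sin\vt)\Big(\frac1{\cos\vt\sin\vt}-2\Big)\ge0 .
$$
So $u_*\cdot\nabla|x_1-x_2|\ge c>0$ in $Q\setminus\Gamma$. The angular component $\psi_*/|x|$ of $u_*$ is bounded, and the radial component is $\frac2\pi\log(|x|/d)+O(1)$. It therefore suffices to take a multiple of $((|x_1|-|x_2|)^2+\beta^2|x|^2)^{1/2}$ with $\beta$ small, and to smooth its angular profile in thin sectors around the axes.

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and set $\varphi=w\,\chi(q)$. Then $\varphi=w$ in $B_1$, $\varphi$ is supported in $\overline{B_M}$, and $d/\sqrt2\le w\le d$ in $Q$. From now on $a$ and $M$ count as absolute constants.

\begin{proof}[Proof of Theorem \ref{blow}]
The usual energy estimates give a unique local solution in $\bigcap_kH^k$, which continues as long as $\int\|\nabla\theta\|_{L^\infty}dt$ is finite. It is symmetric by uniqueness, and its $L^2$ and $L^\infty$ norms do not increase. On functions odd in both variables, $e^{s\Delta}$ acts as the Dirichlet heat semigroup of $Q$. So $\LL\theta\le0$ at a negative minimum in $Q$, and $\theta\ge0$ in $Q$ for all time. In $Q$ we thus have
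$$
\omega:=1-\theta\in[0,1],\qquad u=u_*-u[\omega].
$$
We measure the deficit at scale $r$ by
$$
I(r,t)=r^{-2}\int_Q\omega(x,t)\,\varphi(x/r)\,dx .
$$

We shall choose small absolute constants $\delta$ and $c_1\le v$, then a small $r_0<1/(8M)$ depending on $\LL$, and finally $\varepsilon_0$. Put
$$
\ell(t)=\ell_0-c_1t,\qquad \ell_0=C_1\varepsilon,\qquad T=\ell_0/c_1 .
$$
For $\ell_0\le r\le1/M$ we have $I(r,0)\le C(\varepsilon/r)^2$, which is at most $\delta/4$ for a suitable $C_1=C_1(\delta)\ge2$. We may assume $\ell_0\le r_0/M$ and $T\le r_0$.

Suppose that $T_*>T$. Let $t_1<T$ be such that
\begin{equation}\label{boot}
I(r,t)\le\delta\qquad\mbox{for }0\le t\le t_1,\quad\ell(t)\le r\le1/M .
\end{equation}
Splitting according to whether $d\le\sqrt\delta\,r$, and summing over dyadic annuli, we get for the same $r$ and $t$
\begin{equation}\label{small}
\int_{Q\cap B_r}\!\omega\,d\le2\delta r^3,\qquad\int_{Q\cap B_r}\!\omega\le C\sqrt\delta\,r^2,\qquad
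r\int_{Q\setminus B_r}\frac{\omega\,dy}{|y|^3}\le C(\sqrt\delta+r).
\end{equation}
The argument has two parts. In the first we show that the fluid entering through $\Gamma$ carries almost no deficit. In the second we use this to replace $\delta$ by $\delta/2$ in \eqref{boot}.

\medskip
\emph{Part one.} We claim that
\begin{equation}\label{clean}
\omega(x,t)\le C\,m(2r_0)\qquad\mbox{for }t\le t_1,\quad x\in\Gamma,\quad\ell(t)\le|x|\le r_0 .
\end{equation}
Fix $t_2\le t_1$ and $L_2\in[\ell(t_2),r_0]$. For $0\le t\le t_2$ let $L(t)=L_2+v(t_2-t)$, so that $\ell(t)\le L(t)\le2r_0$. Introduce the variables
$$
x=L(t)(\mathbf e+ay),\qquad d\sigma=dt/L(t),\qquad\Theta(y,\sigma)=1-\theta(x,t),
$$
with $\sigma=0$ at $t=0$. Let $\TT=\nabla^\perp\A$, which commutes with this change of variables. Let $\zeta(y)$ be a cutoff supported in $B_5$ and equal to $1$ on $B_4$. On $B_3$ we have
\begin{equation}\label{sim}
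\pp_\sigma\Theta+\big(vy+b-\gamma\TT(\zeta\Theta)\big)\cdot\nabla\Theta+\LL_\sigma\Theta=0 .
\end{equation}
Here $\gamma=1/a$, the operator $\LL_\sigma$ has kernel $J_\sigma(z)=a^2L^3J(aLz)$, and
$$
b=a^{-1}(u_*+v\mathbf e)-a^{-1}\big(u[\omega]-\TT(\zeta\Theta)\big).
$$

The field $b$ is divergence free. On $B_3$ the last bracket is an integral of $\omega$ against a nonsingular kernel. By \eqref{far} and \eqref{small} with $r=4L$, its $C^3(B_3)$ norm is at most $C(\sqrt\delta+r_0)$. Hence \eqref{aper} gives $\|b\|_{C^3(B_3)}\le b_0$ when $\delta$ and $r_0$ are small. We also have $\int_{B_5}\Theta\le C\sqrt\delta$ by \eqref{small}, and $\Theta(\cdot,0)=0$ on $B_5$ because $L(0)\ge\ell_0\ge2\varepsilon$. Finally,
\begin{gather*}
\int\min\{1,|z|\}J_\sigma\,dz=\frac{m(aL)}a,\\
\iint\min\{1,|z|^2\}J_\sigma\,dz\,d\sigma\le\frac1v\int J(z)\int_0^{2r_0}\min\Big\{1,\frac{|z|^2}{a^2L^2}\Big\}dL\,dz\le C\,m(2r_0).
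\end{gather*}
Lemma \ref{local} now yields $\Theta\le Cm(2r_0)$ on $B_1$. Taking $t=t_2$ proves \eqref{clean}.

\medskip
\emph{Part two.} Let $\ell(t)\le r\le r_1:=r_0/M$. We claim that, for an absolute constant $c_0>0$,
\begin{equation}\label{decay}
\pp_tI(r,t)\le\frac{c_0}r\Big(\frac\delta4-I(r,t)\Big).
\end{equation}
Rescale space and time so that $r=1$. The rescaled dissipation satisfies $\|\LL\varphi\|_{L^1}\le Cm(r_0)$. Since $\varphi$ vanishes on $\pp Q$, we have $\int_Qu\cdot\nabla\varphi=0$, and so
\begin{equation}\label{mom}
\frac d{dt}\int_Q\omega\varphi\le\int_Q\omega\,u_*\cdot\nabla\varphi-\int_Q\omega\,u[\omega]\cdot\nabla\varphi+Cm(r_0).
\end{equation}

Let $N\ge4$ be large and $h>0$ small. We have $u_*\cdot\nabla\varphi=-\chi(q)W+w\chi'(q)\,u_*\cdot\nabla q$, and $1\le|x|\le M$ wherever $\chi'(q)\ne0$. By \eqref{gauge} and \eqref{clean},
\begin{equation}\label{back}
\int_Q\omega\,u_*\cdot\nabla\varphi\le-\int_Q\chi(q)W\omega-c\log(1/h)\int_{Q\cap\{d<h\}}\omega\,d\,|\chi'(q)|+Cm(2r_0).
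\end{equation}

We turn to the quadratic term in \eqref{mom}. Note that $|\pp_1\varphi|\le Cx_2/|x|$ and $|\pp_2\varphi|\le Cx_1/|x|$ in $Q$. By \eqref{far} and \eqref{small}, the velocity generated by the part of $\omega$ outside $B_{4M}$ contributes at most $C(\sqrt\delta+r_0)\delta$. After symmetrization, the remaining contribution is $\iint k(x,y)\omega(x)\omega(y)$ over $(Q\cap B_{4M})^2$, where
\begin{align*}
k(x,y)&=-\tfrac12\big(\nabla\varphi(x)\cdot\nabla_x^\perp+\nabla\varphi(y)\cdot\nabla_y^\perp\big)\GG(x,y)\\
&=-\tfrac12\big(H(y)-H(\tilde y)-H(\bar y)+H(-y)\big),\\
H(y)&=(\nabla\varphi(x)-\nabla\varphi(y))\cdot(\nabla^\perp K)(x-y).
\end{align*}

The pairs with both points in $B_1$ give exactly the left side of \eqref{key}, with $g$ the symmetric extension of $\omega\mathbf 1_{B_1}$. Since $\omega^2\le\omega$, they contribute at most $0.997\int_Q\chi(q)W\omega$.

For the other pairs we may assume $d(y)\le d(x)$, at the cost of a factor $2$. If $|x-y|\ge\frac14$, the oddness of $\GG$ and the bounds on $\nabla\varphi$ give $|k|\le Cd(x)$. These pairs contribute at most $C\delta^{3/2}$.

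If $|x-y|<\frac14$, then $|x|,|y|\ge\frac34$. There $\varphi$ is smooth and $|k|\le C/|x-y|$. We have $\int_{Q\cap B_{4M}}\omega(y)|x-y|^{-1}dy\le C\delta^{1/4}$ by \eqref{small}. So those pairs for which $d(x)\ge h$ contribute at most $Ch^{-1}\delta^{5/4}$.

There remain the pairs with $|x-y|<\frac14$ and, say, $y_1\le x_1<h$. For these, $H(-y)-H(\bar y)=O(x_1)$, which contributes at most $C\delta^{3/2}$. We split the other two terms as follows.
\begin{itemize}
\item If $|x-y|\ge Nx_1$, then $|H(y)-H(\tilde y)|\le Cx_1|x-y|^{-2}$. The integral of this bound over such $y$ in the strip $0<y_1<x_1$ is at most $Cx_1/N$.
\item On the $x_2$-axis, $\pp_1^2\varphi=\pp_2^2\varphi=0$ and $\pp_1\pp_2\varphi=\chi'(q)\pp_2q$. Hence $|\nabla^2\varphi|\le C|\chi'(q(x))|+C_Nh$ within distance $(N+2)x_1$ of $x$. The integral of $|H(y)|+|H(\tilde y)|$ over $|x-y|\le Nx_1$ is therefore at most $C_Nx_1(|\chi'(q(x))|+h)$.
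\end{itemize}
Adding all contributions,
\begin{align*}
-\int_Q\omega\,u[\omega]\cdot\nabla\varphi\le{}&0.997\int_Q\chi(q)W\omega+C_N\int_{Q\cap\{d<h\}}\omega\,d\,|\chi'(q)|\\
&+C\big(N^{-1}+C_Nh+h^{-1}\delta^{1/4}+r_0\big)\delta .
\end{align*}

By Theorem \ref{ineq}, $0.003\,\chi(q)W\ge c_0\varphi$ in $Q$, with $c_0=10^{-3}/M$. Choose $N$ large. Then choose $h$ so small that $C_N\le c\log(1/h)$ and $C_Nh$ is small. Then choose $\delta$, and finally $r_0$. With these choices \eqref{mom} and \eqref{back} give \eqref{decay}.

\medskip
We can now close the argument. For $r_1\le r\le1/M$, the $L^2$ bounds on $\theta$ and $u$ give $|\pp_tI|\le C(r_1,\LL)$. Thus $I\le\delta/2$ at these scales up to time $T$, provided $\varepsilon_0$ is small. For $\ell(t)\le r\le r_1$, \eqref{small} gives $|\pp_rI|\le C\delta/r$. If $c_1$ is small, then along each line $r=\ell(t)+s$, $s\ge0$, we obtain from \eqref{decay}
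$$
\frac d{dt}I(\ell(t)+s,t)\le\frac{c_0}r\Big(\frac\delta2-I\Big)\qquad\mbox{whenever }r\le r_1 .
$$
Every such line enters the region $r\le r_1$ at $t=0$ or at $r=r_1$, and $I\le\delta/2$ there. Hence \eqref{boot} holds with $\delta/2$ in place of $\delta$.

By continuity, \eqref{boot} and \eqref{clean} hold for every $t_1<T$. For $r_0$ small this gives $\theta(\ell(t)\mathbf e,t)\ge\frac12$, while $\theta(0,t)=0$. Therefore $\|\nabla\theta(t)\|_{L^\infty}\ge1/(2\ell(t))\to\infty$ as $t\to T$, contradicting $T_*>T$.
\end{proof}

It remains to prove the lemma used in Part one. It says that a rough perturbation of small mass and of one sign cannot travel against an outflow, even if its amplitude is not small. The bound does not depend on the length of the time interval.

\begin{lemma}\label{local}
There is an absolute constant $b_0>0$ such that for every $\gamma\ge1$ there are $\delta_1,C>0$ with the following property. Let $\Theta:\R^2\times[0,\sigma_1]\to[0,2]$ be smooth with bounded derivatives, and let it solve \eqref{sim} on $B_3$. Let the kernels $J_\sigma$ be mixtures of Gaussians, depending continuously on $\sigma$, and put
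$$
\nu(\sigma)=\int\min\{1,|z|^2\}J_\sigma\,dz,\qquad\bar\nu=\sup_\sigma\int\min\{1,|z|\}J_\sigma\,dz+\int_0^{\sigma_1}\nu\,d\sigma .
$$
Assume that $\Theta(\cdot,0)=0$ on $B_5$, that $\bar\nu\le\delta_1$, and that for all $\sigma$
$$
\nabla\cdot b=0,\qquad\|b\|_{C^3(B_3)}\le b_0,\qquad\int_{B_5}\Theta\,dy\le\delta_1 .
$$
Then $\Theta\le C\bar\nu$ on $B_1\times[0,\sigma_1]$.
\end{lemma}

\begin{proof}
We write $\Theta=f+g$, where $f$ is smooth and small and absorbs all long-range effects of $g$. We then show that $g$ stays outside $B_1$. No constant below depends on $\sigma_1$ or on the auxiliary parameter $\eta_0$.

\smallskip
\emph{The decomposition.} Let $\eta=\eta_0e^\sigma$, where $\eta_0$ is so small that $\eta$ is small on $[0,\sigma_1]$. Set
$$
\rho(y)=\eta+\min\{(|y|^2-1)_+,4\}.
$$
Let $\chi_1:[0,\infty)\to[0,1]$ be smooth, with $\chi_1=0$ on $[0,\frac1{40}]$ and $\chi_1=1$ on $[\frac1{20},\infty)$. Write $\chi_1(y,z)=\chi_1(|y-z|/\rho(z))$, and define
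$$
\TT^\sharp g(y)=\int\chi_1(y,z)\nabla^\perp K(y-z)g(z)\,dz,\qquad
\LL^\sharp g(y)=\int\chi_1(y,z)J_\sigma(y-z)g(z)\,dz .
$$
The operator $\TT^\flat=\TT-\TT^\sharp$ couples $y$ only to points of the ball $B^y=B(y,\rho(y)/10)$, on which $\rho$ is comparable to $\rho(y)$.

Let $\zeta_0$ be a cutoff supported in $B_3$ and equal to $1$ on $B_2$. With $g=\Theta-f$, let $f$ solve
\begin{equation}\label{feq}
\begin{gathered}
\pp_\sigma f+(vy+\beta)\cdot\nabla f+\LL_\sigma f=\zeta_0\LL^\sharp g,\qquad f(\cdot,0)=0,\\
\beta=\zeta_0\big(b-\gamma\TT(\zeta f)-\gamma\TT^\sharp(\zeta g)\big).
\end{gathered}
\end{equation}
For fixed $\eta_0$ the operators $\TT^\sharp$ and $\LL^\sharp$ are smoothing. So \eqref{feq} has a local solution in $H^3$, which continues while
$$
\|f\|_X=\|f\|_{L^\infty}+\|\nabla^2f\|_{L^2}+\|\nabla^3f\|_{L^2}
$$
is bounded. On $B_2$ the remainder satisfies
\begin{equation}\label{geq}
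\pp_\sigma g+V\cdot\nabla g+\LL_\sigma g+\LL^\sharp g=\gamma\,\TT^\flat g\cdot\nabla f,\qquad V=vy+\beta-\gamma\TT^\flat g .
\end{equation}
Here $V$ is the drift in \eqref{sim}, so $\nabla\cdot V=2v$.

For a small $\lambda>0$ define the convex function
$$
F(s)=\frac{s^2}{2\lambda}\quad(|s|\le\lambda),\qquad F(s)=|s|-\frac\lambda2\quad(|s|\ge\lambda).
$$
We abbreviate $F(g)$ to $F$ and put $\bar E=\int_{B_5}F\rho^{-14}$. We argue by continuity under the hypotheses
\begin{equation}\label{boot2}
\|f\|_X\le\delta_1^{1/2}\le\lambda,\qquad\bar E\le\delta_1^{1/4}.
\end{equation}
Because $\Theta\ge0$, they imply $-\lambda\le g\le3$. Consequently
\begin{equation}\label{huber}
g^2+F^2\le CF,\qquad(g-F)^2\le C\lambda F,\qquad F'(g)^2\le2F/\lambda .
\end{equation}

\smallskip
\emph{The estimate for $f$.} For $k\le3$ and $|z|\le1$ we have $|\nabla^kJ_\sigma(z)|\le C\nu|z|^{-7}$. Also $\int_{B_5}|g|\rho^{-7}\le C\bar E^{1/2}$ by \eqref{huber}. Hence
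$$
\|\LL^\sharp g\|_{C^3(B_3)}\le C\nu,\qquad\|\beta\|_{H^3}\le Cb_0+C\gamma\big(\|f\|_X+\bar E^{1/2}\big).
$$
The maximum principle gives $\|f\|_{L^\infty}\le C\bar\nu$. In two dimensions the drift $vy$ damps $\|\nabla^kf\|_{L^2}$ at the rate $(k-1)v$. Since $\beta$ is supported in $B_3$, the standard commutator estimate shows that $Y=\|\nabla^2f\|_{L^2}+\|\nabla^3f\|_{L^2}$ obeys
$$
Y'\le-vY+C\|\beta\|_{H^3}\|f\|_X+C\nu .
$$
These constants are absolute. If $b_0$ is a small absolute constant and $\delta_1$ is small in terms of $\gamma$, we conclude that
\begin{equation}\label{fest}
\|f\|_X\le C\bar\nu,\qquad|\beta|\le v/8,\qquad\int_{B_5}F\le C\delta_1 .
\end{equation}

\smallskip
\emph{The weight.} Regard the following as functions of $s=|y|^2$:
$$
G=\rho^{-15}e^{-(1-s)_+/\eta},\qquad Z=\int_s^\infty G(s')\chi_2(s')\,ds',
$$
where $\chi_2$ is a cutoff equal to $1$ on $[0,3]$ and supported in $[0,4)$. On each ball $B^y$ the function $G$ is comparable to $G(y)$. Moreover
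$$
|\nabla Z|\le CG,\qquad|\nabla^2Z|\le CG/\rho,\qquad Z\le C\rho^{-14},
$$
and $Z\ge c\rho^{-14}$ for $s\le2$. We claim that on $B_5$
\begin{equation}\label{weight}
\pp_\sigma Z+(vy+\beta)\cdot\nabla Z+2vZ\le-c\,(G+\rho^{-14})+C .
\end{equation}
For $s\ge3$ all terms are bounded. For $\frac14\le s\le3$ we have $(vy+\beta)\cdot\nabla Z\le-\frac32vsG$. For $1\le s\le3$ we also have $\pp_\sigma Z\le0$, $Z\le sG/14$ and $\rho^{-14}\le3G$, which gives \eqref{weight} there. For $s\le1$,
$$
Z=Z|_{s=1}+\eta^{-14}\big(1-e^{-(1-s)/\eta}\big).
$$
As $\eta\to0$, $Z|_{s=1}\sim\eta^{-14}/14$ and $\pp_\sigma Z|_{s=1}\sim-\eta^{-14}$. So $\pp_\sigma Z\le-13Z$ for $s\le1$. Finally $G=o(Z)$ for $s\le\frac14$. This proves \eqref{weight}.

\smallskip
\emph{The estimate for $g$.} Let $E=\int FZ$ and $D=\int_{B_5}F\,(G+\rho^{-14})$. From \eqref{geq}, \eqref{fest} and \eqref{weight},
$$
E'\le-cD+C\delta_1+J_1+J_2+J_3,
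$$
where
\begin{gather*}
J_1=-\gamma\int F\,\TT^\flat g\cdot\nabla Z,\qquad J_2=\gamma\int F'(g)\,(\TT^\flat g\cdot\nabla f)\,Z,\\
J_3=-\int F'(g)\,(\LL_\sigma g+\LL^\sharp g)\,Z .
\end{gather*}
On each ball $B^y$, $\TT^\flat$ differs from a localization of $\TT$ by an averaging operator. It is therefore bounded on $L^2$ with either of the weights $G$ and $\rho^{-14}$. By \eqref{huber},
$$
|J_2|\le C\gamma\lambda^{-1/2}\|f\|_X\,D .
$$

In $J_1$ write $g=F+(g-F)$. By \eqref{huber}, the second piece contributes at most $C\gamma\lambda^{1/2}D$. For the first piece we use the oddness of $\nabla^\perp K$. The function $(1-\chi_1(y,z))\nabla Z(y)$ changes by at most $CG(y)|y-z|/\rho(y)$ when $y$ and $z$ are exchanged. Hence
\begin{align*}
\Big|\int F\,\TT^\flat F\cdot\nabla Z\Big|&\le C\int_{B_3}\frac{FG}\rho(y)\int_{B^y}\frac{F(z)}{|y-z|}\,dz\,dy\\
&\le C\int_{B_3}\frac{FG}\rho(y)\Big(\int_{B^y}F\Big)^{1/2}dy\le C\bar E^{1/2}D .
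\end{align*}

For $J_3$, convexity and $F(0)=0$ give
$$
F'(g(y))\big(g(y)-(1-\chi_1)g(z)\big)\ge F(y)-(1-\chi_1)F(z).
$$
Multiply by $Z(y)J_\sigma(y-z)$, integrate, and exchange $y$ and $z$ in the first term on the right. This yields
$$
J_3\le\int F(z)\int(1-\chi_1(y,z))\,|Z(y)-Z(z)|\,J_\sigma(y-z)\,dy\,dz\le C\bar\nu D .
$$

Choose $\lambda$ small in terms of $\gamma$, and then $\delta_1$ small. We get $J_1+J_2+J_3\le cD/2$, so that $E'\le-c'E+C\delta_1$ with $c'>0$. Since $E(0)=0$, we have $E\le C\delta_1$, and then $\bar E\le C\delta_1$ by \eqref{fest}. This and \eqref{fest} improve \eqref{boot2}, so all the estimates hold on $[0,\sigma_1]$. In particular
$$
\int_{B_1}F(\Theta-f)\,dy\le C\eta^{14},\qquad\|f\|_{L^\infty}\le C\bar\nu .
$$
Letting $\eta_0\to0$ gives $\Theta\le C\bar\nu$ on $B_1$.
\end{proof}

\section{The weighted inequality}\label{sec3}

Here we prove Theorem \ref{ineq}. The Mellin transform reduces \eqref{key} to an inequality for a tridiagonal form depending on one real parameter. All rows but the first are handled together by a telescoping sum, and the first leads to a $2\times2$ determinant. The numerical constants come from evaluating the displayed elementary functions at the stated points.

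\begin{proof}[Proof of Theorem \ref{ineq}]
\emph{A lower bound for $W$.} We have $\nabla w=(\sin^3\vt,\cos^3\vt)$. From \eqref{ustar} and the power series of $\artanh$, in $Q$
$$
W=\frac2\pi\sin2\vt\sum_{n\ge1}\frac{\cos^{2n}\vt+\sin^{2n}\vt}{4n^2-1}.
$$
Use $\cos^{2n}\vt+\sin^{2n}\vt\ge2^{1-n}\big(1+\binom n2\cos^22\vt\big)$ and keep the first nine terms. This gives $W\ge\sin2\vt\,(0.2398+0.0504\cos^22\vt)$. The first assertion follows, since $\sin2\vt=2w/|x|$. Moreover, in $Q$,
$$
W_0:=|\sin2\vt|\,(0.239+0.05\cos^22\vt)\le0.997\,W .
$$
By symmetry it now suffices to show that
\begin{equation}\label{goal}
-\int_{\R^2}g\,(\nabla^\perp\A g)\cdot\nabla w\,dx\le\int_{\R^2}W_0\,g^2\,dx .
\end{equation}

\smallskip
\emph{Reduction to sequences.} Both sides of \eqref{goal} are continuous on $L^2$. We may thus assume that $g$ is a finite sum of terms $g_k(r)\sin k\vt$, with $k\in\{2,6,10,\dots\}$ and $g_k\in C_c^\infty(0,\infty)$. Write
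$$
g_k(r)=\frac1{2\pi}\int_\R z_k(\tau)\,r^{-1-i\tau}\,d\tau .
$$
By Plancherel's theorem we can treat each $\tau$ separately, and by conjugation we can take $\tau\ge0$.

The Fourier transform maps $r^{-s}\sin k\vt$ to
$$
(-i)^k\,2^{1-s}\,\frac{\Gamma(\frac{k+2-s}2)}{\Gamma(\frac{k+s}2)}\,r^{s-2}\sin k\vt ,
$$
and the symbol of $\A$ is $r^{-1}\cos2\vt$. Therefore $\A$ maps $r^{-1-i\tau}\sum z_k\sin k\vt$ to
$$
-r^{-i\tau}\sum_{j=4,8,\dots}\frac{E_j\,(z_{j-2}+\Omega_jz_{j+2})}{2(j-i\tau)}\,\sin j\vt,
$$
where
$$
E_j=\frac{\Gamma(\frac{j+i\tau}2)\,\Gamma(\frac{j-1-i\tau}2)}{\Gamma(\frac{j-i\tau}2)\,\Gamma(\frac{j-1+i\tau}2)},\qquad
\Omega_j=\frac{(j-1-i\tau)(j+1-i\tau)}{(j-1+i\tau)(j+1+i\tau)}.
$$
Since $w=\frac12r\sin2\vt$,
$$
-\nabla^\perp(r^{-i\tau}\sin j\vt)\cdot\nabla w=\tfrac14r^{-1-i\tau}\big((j+2i\tau)\sin(j+2)\vt-(j-2i\tau)\sin(j-2)\vt\big).
$$
So the left side of \eqref{goal} corresponds to $\frac\pi8\sum_jH_j$, where
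\begin{align*}
H_j&=\RE\frac{E_j(z_{j-2}+\Omega_jz_{j+2})\big((j-2i\tau)\bar z_{j-2}-(j+2i\tau)\bar z_{j+2}\big)}{j-i\tau}\\
&=:a_j|z_{j-2}|^2-b_j|z_{j+2}|^2+\RE(o_j\bar z_{j-2}z_{j+2}).
\end{align*}

The right side of \eqref{goal} corresponds to the form with matrix $\frac12\big(t(\frac{k-k'}2)-t(\frac{k+k'}2)\big)$. Here, for even $n$,
$$
t(n)=\int_0^{2\pi}W_0\cos2n\vt\,d\vt=\frac{1.006}{1-n^2}+\frac{0.15}{9-n^2}.
$$
The sequence $t(2),t(4),\dots$ is increasing, so the off-diagonal entries are negative. The sum of row $k$ is
$$
\frac12\sum_{|n|<k/2,\ n\ \rm even}t(n)=\frac{1.006}k+0.05\Big(\frac1{k-4}+\frac1k+\frac1{k+4}\Big).
$$
Write the form as row sums plus squared differences, and keep only the differences of neighbors. The form is then seen to be at least $\frac\pi8$ times
\begin{equation}\label{rhs}
\sum_k\rho_k|z_k|^2+\sum_j\gamma_j|z_{j-2}-z_{j+2}|^2,
\end{equation}
with
$$
\rho_2=1.302,\quad\rho_6=0.524,\quad\rho_k=2.94/k\ \ (k\ge10),\qquad\gamma_4=0.276,\quad\gamma_j=0.364\ \ (j\ge8).
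$$
We must show that $\sum_jH_j$ does not exceed \eqref{rhs}.

\smallskip
\emph{The coefficients.} For $\RE x>0$ there is the classical continued fraction \cite[Chapter 12, Entry 25]{Be}
$$
\frac{4\,\Gamma(\frac{x+3}4)^2}{\Gamma(\frac{x+1}4)^2}=x+\cfrac{1^2}{2x+\cfrac{3^2}{2x+\cfrac{5^2}{2x+\cdots}}}\ .
$$
For $x=2p_0+2i\tau$ with $p_0=j-\frac32$, the left side has the same argument as $E_j$. The sector $|\arg z|\le\arg x$ is invariant under sums and inversion. So the right side equals $x+y$, with $y$ in this sector and $\RE y\le1/(4p_0)$. It follows that
\begin{equation}\label{phase}
E_j=\frac{p+i\tau}{\sqrt{p^2+\tau^2}}\qquad\mbox{for some }p\mbox{ with }\quad j-\tfrac32\le p\le j-\tfrac32+\frac{0.256}{j-\frac32}.
\end{equation}
Put
\begin{gather*}
X=\tau^2,\qquad S=j^2+X,\qquad R=\sqrt{p^2+X},\\
\Pi=(S+1)^2-4j^2,\qquad Y=(j-p)S-p-j .
\end{gather*}
Then $\IM\big[E_j(j-1-i\tau)(j+1-i\tau)(j+i\tau)\big]=\tau Y/R$, and expanding $H_j$ gives
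\begin{equation}\label{coef}
\begin{aligned}
a_j&=\frac{pj^2+(2p+j)X}{RS},& b_j&=a_j+\frac{4(1+X)XY}{R\,\Pi S},\\
\RE o_j&=\frac{4(2j^2-1-X)XY}{R\,\Pi S},\qquad& |o_j|^2&=\frac{4(j^2+4X)XY^2}{R^2\,\Pi S^2}.
\end{aligned}
\end{equation}
We shall use that $0<Y\le\frac32(S-3)$ and $(S-1)^2\le\Pi\le(S+1)^2$. As a function of $p$, the expression for $a_j$ is nondecreasing, with derivative at most $2X/R^3\le0.77/p$.

\smallskip
\emph{The rows $j\ge8$.} Substituting $z_{j-2}=z_{j+2}+(z_{j-2}-z_{j+2})$ in the mixed term, we get
$$
H_j\le a_j|z_{j-2}|^2-a_{j+4}|z_{j+2}|^2+\gamma_j|z_{j-2}-z_{j+2}|^2+\Lambda_j|z_{j+2}|^2,
$$
where
$$
\Lambda_j=a_{j+4}-a_j+\frac{8(j^2-1-X)XY}{R\,\Pi S}+\frac{|o_j|^2}{4\gamma_j}.
$$
We claim that $\Lambda_j\le2.3/j$, which is less than $\rho_{j+2}$. Let $\sigma=X/S\in[0,1)$ and
$$
U=\frac{\sigma}{\sqrt{(j-\frac32)^2+X}}\le\frac{16}{13}\,\frac{\sigma\sqrt{1-\sigma}}j .
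$$

Let $A(j)$ be the expression for $a_j$ with $p=j-\frac32$, regarded as a function of real $j\ge8$. Differentiating, and using $R^2\le S$,
$$
A'=\frac X{SR}\Big(3-\frac{2(j-3)(j-\frac34)}{R^2}-\frac{4j(j-\frac34)}S\Big)\le\frac{3X}{SR}\Big(1-\frac{25j^2}{16S}\Big).
$$
The two factors on the right are nonincreasing in $j$. Together with \eqref{phase} this gives
$$
a_{j+4}-a_j\le\tfrac34U\,(25\sigma-9)_++0.015/j .
$$

If $\sigma\le\frac12$, the third term of $\Lambda_j$ is at most $12U(1-2\sigma)$. If $\sigma\ge\frac12$, then $S\ge2j^2\ge128$. In that case $Y\ge1.335\,S$, $\Pi\le1.016\,S^2$ and $\sigma/R\ge U/1.007$, so the third term is at most $-10.4\,U(2\sigma-1)$. Since $j^2+4X\le4R^2$, we also have $|o_j|^2\le36\,\sigma(1-\sigma)/j^2$. Altogether
$$
j\Lambda_j\le14.77\,\sigma\sqrt{1-\sigma}\,\max\Big\{1-2\sigma,\ \frac7{16}(1-\sigma),\ \frac7{32}\Big\}+3.1\,\sigma(1-\sigma)+0.015 .
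$$
For $\sigma\le0.3$, the coefficient of $14.77$ is at most $\sigma(1-\sigma/2)(1-2\sigma)\le0.11$, and $\sigma(1-\sigma)\le0.21$. For $\sigma\ge0.3$, that coefficient is at most $0.101$, and $\sigma(1-\sigma)\le0.25$. In both cases $j\Lambda_j\le2.3$, as claimed. Summing over $j\ge8$,
$$
\sum_{j\ge8}H_j\le a_8|z_6|^2+\sum_{k\ge10}\rho_k|z_k|^2+\sum_{j\ge8}\gamma_j|z_{j-2}-z_{j+2}|^2 .
$$

\smallskip
\emph{The row $j=4$.} It remains to prove that $H_4+a_8|z_6|^2\le\rho_2|z_2|^2+\rho_6|z_6|^2+\gamma_4|z_2-z_6|^2$. This holds if $a_4<1.578$ and
\begin{equation}\label{det}
P:=(1.578-a_4)(0.8+b_4-a_8)\ge|0.276+o_4/2|^2 .
\end{equation}
For $j=4$ we have $2.5\le p\le2.603$ and $Y\le17.5+1.5X$, and
$$
D:=\Pi S=(9+X)(16+X)(25+X)=3600+769X+50X^2+X^3 .
$$

We first bound the right side of \eqref{det}. For all $X\ge0$,
\begin{gather*}
(17.5+1.5X)^2\le(7+X/8)^2(6.25+X),\\
(4+X)(X+\tfrac{35}3)^2\le(6+X)(6.25+X)(16+X),
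\end{gather*}
as one sees by expanding. Hence $Y/R\le7+X/8$ and $|o_4|^2/4\le9X(6+X)/D\le\frac19$. For $X\ge31$ we have $\RE o_4\le0$. For $X\le31$,
$$
0.276\RE o_4+\frac{|o_4|^2}4\le\frac{X(293.57+5.55X-0.138X^2)}D\le0.2 .
$$
The last step is the inequality $720-139.77X+4.45X^2+0.338X^3\ge0$. The minimum of this cubic on $[0,\infty)$ is attained near $X=8.15$ and exceeds $59$. Thus
\begin{equation}\label{off}
|0.276+o_4/2|^2\le0.277\quad(X\le31),\qquad|0.276+o_4/2|^2\le0.188\quad(X\ge31).
\end{equation}

We next bound $P$ from below. By \eqref{coef},
$$
b_4RD=3600p+(926p+1140)X+(12p+392)X^2+(20-2p)X^3 .
$$
Comparing coefficients, this is at least $14(4+X)(9+X)(16+X)$. Using also \eqref{phase} and the monotonicity of $a_j$ in $p$, we find
\begin{gather*}
\frac{40+9X}{(16+X)\sqrt{6.25+X}}\le a_4\le\frac{41.65+9.21X}{(16+X)\sqrt{6.775+X}},\\
b_4\ge\underline b:=\frac{14(4+X)}{(25+X)\sqrt{6.78+X}},\qquad
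a_8\le\overline a:=\frac{418.6+21.08X}{(64+X)\sqrt{42.77+X}} .
\end{gather*}
The derivative of each of these four functions has the sign of a concave quadratic that is positive at $X=0$. So each function first increases and then decreases. The upper bound for $a_4$ peaks near $X=10.4$, and $\overline a$ peaks near $X=52.3$. Evaluation at the endpoints and at these peaks gives the following table.
$$
\begin{array}{c|c|c|c|c}
X&a_4\le&b_4\ge&a_8\le&P\ge\\ \hline
[5,8]&1.251&1.223&1.145&0.287\\
{[8,15]}&1.257&1.324&1.224&0.288\\
{[15,31]}&1.243&1.423&1.314&0.304\\
{[31,120]}&1.133&1.063&1.342&0.231
\end{array}
$$
For $0\le X\le5$ we have $1\le a_4\le1.218$, $b_4\ge a_4$ and $a_8\le1.099$. Then $P\ge(1.578-a_4)(a_4-0.299)\ge0.33$. For $X\ge120$ we have $a_4\le0.749$, $\overline a\le1.51\,\underline b$ and $\underline b\le1.064$. Then $P\ge0.829\,(0.8-0.543)\ge0.213$.

In view of \eqref{off}, inequality \eqref{det} holds for every $X\ge0$. This proves \eqref{goal}, and with it Theorem \ref{ineq}.
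\end{proof}

\end{document}
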